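\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\EL}{E_{\square}}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Var}{Var}

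\begin{document}

\title[A computable entanglement measure]{Square lattices and a computable, faithful, monogamous entanglement measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an entanglement measure for finite-dimensional bipartite states that is normalized, faithful, convex, monotone under LOCC, additive, monogamous, and asymptotically continuous, and that can be computed to any fixed accuracy in quasi-polynomial time. Squashed entanglement was the only measure known to have the first seven properties, and it is not known to be computable. We also show that the two measures differ. The construction interpolates between the operator norm and a norm defined by partition functions on the square lattice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{On computability}

An entanglement measure is used by applying its formal properties and then evaluating it, and these two requirements have been hard to reconcile. The standard list of properties is tabulated by Brand\~ao, Christandl, and Yard \cite[Table I]{BCY}: normalization, faithfulness, monotonicity under local operations and classical communication (LOCC), asymptotic continuity, convexity, strong superadditivity, subadditivity, and monogamy. One measure is known to satisfy the entire list, namely the \emph{squashed entanglement} of Christandl and Winter \cite{CW},
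\[
\Esq(\rho_{AB})=\tfrac12\inf\{I(A:B|G):\rho_{ABG}\text{ extends }\rho_{AB}\}.
\]
Its continuity is due to Alicki and Fannes \cite{AF}, its monogamy to Koashi and Winter \cite{KW}, and its faithfulness to \cite{BCY}.

However, no algorithm is known that approximates $\Esq$ to a prescribed accuracy, in any amount of time. Plenio and Virmani \cite{PV} asked whether the dimension of $G$ can be bounded. Ahmed and Smith \cite{AS} recently showed that there is no exact bound, and Wolff, Christandl, Durhuus, Hirche, and Winter \cite{WCDHW} showed that the compression argument which gives approximate bounds for classical auxiliary systems fails for quantum ones. There are semidefinite lower bounds \cite{FF}, but they are not known to converge to $\Esq$.

The other available measures miss part of the list. The logarithmic negativity \cite{VW} and the regularized relative entropies computed by Fang, Fawzi, and Fawzi \cite{FFF} vanish on all states with positive partial transpose, so they are not faithful. The reverse relative entropy of entanglement \cite{LBR} is faithful and additive, but it is infinite on entangled pure states. The entanglement cost and the regularized relative entropy of entanglement are not monogamous \cite{CSW}. Very recently, a new additive and asymptotically continuous measure was obtained in \cite{Conj}; it is shown there not to be monogamous, and \cite[Table 1]{Conj} records the same failure for the conditional entanglement of mutual information. Thus it has remained open whether \emph{any} computable measure satisfies the whole list. Our first main result provides one, which we call the \emph{lattice entanglement}.

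\begin{main}\label{thm:main}
There is a nonnegative function $\EL$ on finite-dimensional bipartite states, symmetric in the two parties, with the following properties. Here $d=\min(d_A,d_B)$, $D=d_Ad_B$, and $C$ is a universal constant.
\begin{enumerate}[(1)]
\item If $\rho_{AB}$ is pure, then $\EL(\rho_{AB})=S(\rho_A)$. In general $E_D\leq\EL\leq\Esq$, where $E_D$ is the distillable entanglement.
\item $\EL(\rho)=0$ if and only if $\rho$ is separable.
\item $\EL$ is convex and does not increase on average under LOCC.
\item $\EL(\rho\otimes\sigma)=\EL(\rho)+\EL(\sigma)$.
\item $\EL$ is monogamous and strongly superadditive:
\[
\EL(\rho_{A:BB'})\geq\EL(\rho_{A:B})+\EL(\rho_{A:B'}),\qquad
\EL(\rho_{AA':BB'})\geq\EL(\rho_{A:B})+\EL(\rho_{A':B'}).
\]
\item $|\EL(\rho)-\EL(\sigma)|\leq C\norm{\rho-\sigma}_1^{1/2}\log d$.
\item Given $\rho$ with entries in $\Q(i)$ and a rational $0<\epsilon\leq\log d$, a deterministic algorithm computes $\EL(\rho)$ to within $\epsilon$. Its running time is $D^{O(\epsilon^{-1}\log D)}$ times a polynomial in the length of the input.
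\end{enumerate}
\end{main}

In particular, a fixed additive error takes quasi-polynomial time, and an error that is a fixed fraction of $\log D$ takes polynomial time. The theorem does not decide whether $\Esq$ itself is computable.

\subsection{On uniqueness}

Since $\Esq$ was the only known example, one could also ask whether properties (1)--(6) characterize it. A weaker question is whether they imply its other main feature, that it bounds the distillable secret key from above \cite{Christandl}. Our second main result answers both questions negatively.

\begin{main}\label{thm:key}
For each $n\geq2$ there is a state $\gamma_n$ on $\C^{2n}\otimes\C^{2n}$ whose distillable key, and hence whose squashed entanglement, is at least $\log2$, while $\EL(\gamma_n)\leq2/\sqrt n$.
\end{main}

The construction has two parts. First, we regard an operator on $A\otimes B$ as the vertex weight of a lattice model, in which horizontal lines carry $A$ and vertical lines carry $B$. The partition function per site is a multiplicative norm $\kappa$. Monogamy will come from placing two vertices side by side, and computability from the fact that the boundary of a large square is negligible. We claim no novelty for this kind of norm. The underlying inequality is the chessboard estimate of reflection positivity \cite{FILS}, and related constructions give graph norms \cite{CL} and entanglement monotones for multipartite pure states \cite{GJK}. The nine-site network that compares $\kappa$ with conditional mutual information has the shape of Baxter's corner transfer matrix ansatz \cite{Baxter}.

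Second, we interpolate between the operator norm and $\kappa$, and differentiate at the endpoint. This is a familiar way to obtain entropic quantities from norms; see \cite{Beigi,Wilde,SBT}. Additivity is then immediate. The main work is a perturbation estimate (Proposition \ref{prop:perturb}), from which we deduce continuity, monogamy, the comparison with $\Esq$, and the rate of convergence needed for the algorithm.

\subsection{Organization of this paper}

Notation and quoted results are collected in \S\ref{sec:prelim}. The norm $\kappa$ is studied in \S\ref{sec:norm}. In \S\ref{sec:measure} we define $\EL$ and prove parts (1)--(6) of Theorem \ref{thm:main}, and in \S\ref{sec:algorithm} we give the algorithm. Theorem \ref{thm:key} is proved in \S\ref{sec:further}, which ends with a comparison to the tempered negativity and some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bipartite states}

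We refer to \cite{PV} for background on entanglement measures. Our conventions are as follows.
\begin{itemize}
\item Hilbert spaces are finite-dimensional and have fixed orthonormal bases, and $d_A=\dim A$. Logarithms are natural.
\item $\norm{\cdot}_p$ is the Schatten norm for the unnormalized trace, $R^\Gamma$ is the partial transpose on $B$, and $\re R=(R+R^*)/2$.
\item $S$ is the von Neumann entropy, and $I(A:B|G)=S(AG)+S(BG)-S(ABG)-S(G)$.
\item LOCC protocols have finitely many rounds and outcomes. The maximally entangled state of Schmidt rank $M$ is denoted by $\Phi_M$. On pure states, both $E_D$ and $\Esq$ equal the entropy of a marginal \cite{BBPS,CW}.
\item For self-adjoint $H$, we write $\sep(H)$ for the maximum of $\tr(H\sigma)$ over separable states $\sigma$.
\item $C$ denotes a universal constant that may change from line to line.
\end{itemize}

We will use the finite quantum de Finetti theorem in the following form.

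\begin{fact}[\cite{CKMR}; see also {\cite[\S II]{BCY}}]\label{fact:definetti}
If $\sigma$ is a state on $A\otimes B^{\otimes k}$, then $k^{-1}\sum_i\sigma_{AB_i}$ is within $4d_B^2/k$ of a separable state in trace norm. Hence for self-adjoint $H$ on $A\otimes B$,
\[
\sum_{i=1}^kH_{AB_i}\leq k\sep(H)+4d_B^2\norm{H}_\infty.
\]
\end{fact}

\subsection{Analytic functions on a strip}

Let $\bS=\{z:0<\re z<1\}$, with boundary lines $\partial_j=\{\re z=j\}$. For $t\in(0,1)$, let $\omega_t$ be the harmonic measure at $t$, so that $\omega_t(\partial_1)=t$. A bounded analytic function $F$ on $\bS$ has boundary values almost everywhere, and $F(t)=\int F\,d\omega_t$. If $F$ is scalar, then $\log|F(t)|\leq\int\log|F|\,d\omega_t$. We call $F$ \emph{admissible} if it is bounded and continuous on $\overline\bS$ and analytic on $\bS$.

\begin{fact}[Duality for complex interpolation {\cite[\S4.5]{BL}}]\label{fact:duality}
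Let $\nu_0,\nu_1$ be norms on a finite-dimensional complex vector space, and put
\[
\nu_t(x)=\inf\Bigl\{\max_{j=0,1}\sup_{z\in\partial_j}\nu_j(F(z)):F\text{ admissible},\ F(t)=x\Bigr\}.
\]
Then the dual norm of $\nu_t$ is given by the same formula applied to the dual norms of $\nu_0$ and $\nu_1$.
\end{fact}

The next statement is transferred from the disk by a conformal map.

\begin{fact}[Matrix Riesz factorization {\cite[Theorem 4]{Sarason}}]\label{fact:factor}
Let $X:\bS\to M_n(\C)$ be analytic with $\norm{X(z)}_1\leq1$. Then $X=ab$ for analytic $a,b:\bS\to M_n(\C)$ with $\norm{a(z)}_2\leq1$ and $\norm{b(z)}_2\leq1$.
\end{fact}

\begin{lem}\label{lem:harnack}
If $F:\bS\to\C$ is analytic, $|F|\leq1$, and $0<s\leq t\leq1/2$, then
\[
1-\re F(t)\leq\frac ts(1+3t^2)\bigl(1-\re F(s)\bigr).
\]
\end{lem}

\begin{proof}
If $h\geq0$ is harmonic on the right half-plane, then $h(x)/x$ is nonincreasing for $x>0$, by the Poisson representation. Since $z\mapsto\tan(\pi z/2)$ maps $\bS$ conformally onto that half-plane, the inequality holds with the factor $\tan(\pi t/2)/\tan(\pi s/2)$. Now use $x\leq\tan x\leq x+x^3$ on $[0,\pi/4]$.
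\end{proof}

\section{A norm from the square lattice}\label{sec:norm}

\subsection{Tiles and the chessboard estimate}

A \emph{tile} is a complex array $T(a,a',b,b')$, where each index ranges over its own finite nonempty set. The four indices are the west, east, south, and north \emph{legs}, in that order. A leg is \emph{trivial} if its index set has one element. The two \emph{reflections}
\[
(\theta_1T)(a,a',b,b')=\overline{T(a',a,b,b')},\qquad
(\theta_2T)(a,a',b,b')=\overline{T(a,a',b',b)}
\]
are commuting involutions. The tensor product of two tiles is formed leg by leg.

Throughout, $p$ and $q$ are positive even integers. Suppose that tiles $T_{ij}$ are placed on the torus $\Z/p\times\Z/q$ so that facing legs have the same index set. We write $Z((T_{ij}))$ for their \emph{contraction}, that is, the sum over all labelings of the edges of the product of the entries of the tiles. Put
\[
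Z_{p,q}(T)=Z\bigl((\theta_1^i\theta_2^jT)_{i,j}\bigr),\qquad
\norm{T}_{p,q}=Z_{p,q}(T)^{1/pq}.
\]

\begin{lem}\label{lem:chess}
We have $Z_{p,q}(T)\geq0$, and every array of matching tiles satisfies
\begin{equation}\label{eq:chess}
|Z((T_{ij}))|\leq\prod_{i,j}\norm{T_{ij}}_{p,q}.
\end{equation}
The limit $\kappa(T)=\lim_{p,q\to\infty}\norm{T}_{p,q}$ exists. If the index sets of $T$ have at most $D$ elements, then
\begin{equation}\label{eq:finite}
\kappa(T)\leq\norm{T}_{p,q}\leq D^{1/p+1/q}\kappa(T).
\end{equation}
\end{lem}

\begin{proof}
Summing over the vertical edges of column $i$ gives a matrix $M_i$, whose rows and columns are indexed by the west and east legs. Thus $Z((T_{ij}))=\tr(M_1\cdots M_p)$. Applying $\theta_1$ to all the tiles of a column replaces its matrix by the adjoint. In particular, if $M$ is the matrix of the column $(\theta_2^jT)_j$, then $Z_{p,q}(T)=\norm{M}_p^p\geq0$.

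By H\"older's inequality, $|Z((T_{ij}))|\leq\prod_i\norm{M_i}_p$. Here $\norm{M_i}_p^p$ is the contraction of the array $(\theta_1^kT_{ij})_{k,j}$. The same argument applied to the rows of this array bounds its contraction by $\prod_jZ_{p,q}(T_{ij})^{1/q}$. This proves \eqref{eq:chess}.

The matrix $M$ has rank at most $D^q$, and $\norm{T}_{p,q}=\norm{M}_p^{1/q}$. Hence
\[
\norm{T}_{p',q}\leq\norm{T}_{p,q}\leq D^{1/p}\norm{T}_{p',q}\qquad(p'\geq p).
\]
The analogous inequality holds in $q$, and the remaining claims follow.
\end{proof}

\begin{lem}\label{lem:tiles}
The functions $\norm{\cdot}_{p,q}$ and $\kappa$ are norms, and they are multiplicative on tensor products. The norm $\kappa$ is invariant under complex conjugation and the symmetries of the square. Moreover:
\begin{enumerate}[(1)]
\item Place matching tiles on finitely many sites of $\Z^2$, so that every leg facing an empty site is trivial. The absolute value of their contraction is at most the product of their $\kappa$-norms.
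\item Let $T\circ T'$ be obtained by contracting the east leg of $T$ with the west leg of $T'$, merging the two south legs, and merging the two north legs. Then $\kappa(T\circ T')\leq\kappa(T)\kappa(T')$.
\item If the west leg of $T$ is trivial, and $f_{a'}$ is the matrix $(T(a',b,b'))_{b,b'}$, then
\[
\kappa(T)=\Bigl\lVert\sum_{a'}f_{a'}\otimes\overline{f_{a'}}\Bigr\rVert_\infty^{1/2}.
\]
In particular, a matrix $x$ placed on two opposite legs has norm $\norm{x}_\infty$, a matrix placed on two adjacent legs has norm $\norm{x}_4$, and a vector placed on one leg has its Euclidean norm.
\end{enumerate}
\end{lem}

\begin{proof}
Homogeneity and multiplicativity are clear. For the triangle inequality, expand $Z_{p,q}(T+T')$ into $2^{pq}$ contractions and apply \eqref{eq:chess} to each. Reflecting $T$ only translates the array, conjugating $T$ conjugates the real number $Z_{p,q}(T)$, and exchanging the two directions exchanges $p$ and $q$. This gives the invariance.

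For (1), fill the other sites of a large torus with the scalar $1$, apply \eqref{eq:chess}, and let $p,q\to\infty$. For (2), the array defining $Z_{p,q}(T\circ T')$ is a $2p\times q$ array of reflections of $T$ and $T'$. So \eqref{eq:chess} gives $\norm{T\circ T'}_{p,q}\leq\norm{T}_{2p,q}\norm{T'}_{2p,q}$.

For (3), put $\Theta=\sum f_{a'}\otimes\overline{f_{a'}}$. The columns form $p/2$ disconnected pairs. The rows of each pair contribute $\Theta$ and $\Theta^*$ alternately, so the pair contracts to $\norm{\Theta}_q^q$. Hence $\norm{T}_{p,q}=\norm{\Theta}_q^{1/2}$. The special cases follow by making further legs trivial.

Finally, surrounding $T$ by four basis vectors and applying (1) shows that every entry of $T$ is bounded by $\kappa(T)$. So $\kappa$ and $\norm{\cdot}_{p,q}$ are definite.
\end{proof}

\subsection{The norm on bipartite operators}

We identify an operator $R$ on $A\otimes B$ with the tile $R(a,a',b,b')=\bra{ab}R\ket{a'b'}$, and we write
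\[
\kappa^*(X)=\sup\{|\tr(RX)|:\kappa(R)\leq1\}.
\]
Note that $\theta_1R=(R^*)^\Gamma$, $\theta_2R=\overline{R^\Gamma}$, and $\theta_1\theta_2R=R^T$. Assign a copy $A_j$ of $A$ to each row and a copy $B_i$ of $B$ to each column. Then
\begin{equation}\label{eq:product}
Z_{p,q}(R)=\tr\prod_{j=1}^q\prod_{i=1}^p(\theta_1^i\theta_2^jR)_{A_jB_i},
\end{equation}
where the products are in increasing order and the trace is over $A^{\otimes q}\otimes B^{\otimes p}$.

\begin{lem}\label{lem:operators}
Let $d=\min(d_A,d_B)$. The following statements hold, as do those obtained by exchanging the parties.
\begin{enumerate}[(1)]
\item $\kappa(x\otimes y)=\norm{x}_\infty\norm{y}_\infty$ for operators $x$ on $A$ and $y$ on $B$.
\item $\kappa(R_{AB}R'_{AB'})\leq\kappa(R)\kappa(R')$, where the left side refers to the bipartition $A:BB'$. Also, $\kappa((x^*\otimes1)R(y\otimes1))\leq\kappa(R)$ for contractions $x,y:A'\to A$.
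\item $\kappa(\sum_x\ket x\bra x\otimes R_x)\leq\max_x\kappa(R_x)$, where the register $x$ belongs to the first party.
\item $d^{-2}\norm{R}_\infty\leq\kappa(R)\leq d^2\norm{R}_\infty$.
\item $\kappa(R)^2\leq\norm{R}_\infty\norm{R^\Gamma}_\infty$.
\item $\kappa^*(X\otimes Y)\leq\kappa^*(X)\kappa^*(Y)$ for $X$ on $A\otimes B$ and $Y$ on $A'\otimes B'$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from Lemma \ref{lem:tiles}.

(3) The label $x$ is constant along each row. If it takes $m$ values, then $Z_{p,q}$ is a sum of $m^q$ contractions, each bounded by $\max_x\norm{R_x}_{p,q}^{pq}$. Take the $pq$-th root and pass to the limit.

(4) Suppose $d=d_A$, and write $R=\sum_{a,a'}\ket a\bra{a'}\otimes R_{aa'}$. Both norms of each summand equal $\norm{R_{aa'}}_\infty$. This number is at most $\norm{R}_\infty$, and it is at most $\kappa(R)$ by (2).

(5) By \eqref{eq:product}, $Z_{p,q}(R)\leq d_A^qd_B^p(\norm{R}_\infty\norm{R^\Gamma}_\infty)^{pq/2}$.

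(6) By \eqref{eq:finite}, it suffices to prove this for the dual of $\norm{\cdot}_{p,q}$. For a tile $T$ of norm one, let $\lambda_T(R)$ be the contraction of the array $(\theta_1^i\theta_2^jT)$ with the tile at $(0,0)$ replaced by $R$. By \eqref{eq:chess}, $\lambda_T$ is a linear functional of norm one, and $\lambda_T(T)=1$. Every functional $\lambda$ of norm one has this form. Indeed, choose $T$ with $\lambda(T)=\norm{T}_{p,q}=1$. The norm is a root of a real polynomial, so it is differentiable at $T$ and has only one supporting functional there. The claim now follows from $\lambda_T\otimes\lambda_{T'}=\lambda_{T\otimes T'}$.
\end{proof}

\subsection{Behavior near the identity}

The next lemma is the source of faithfulness.

\begin{lem}\label{lem:tangent}
As $\epsilon\downarrow0$, we have $\kappa(1+\epsilon T)\leq1+\epsilon\sep(\re T)+o(\epsilon)$, uniformly for $T$ in any bounded set of operators on $A\otimes B$.
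\end{lem}

\begin{proof}
Let $H=\re T$. The real parts of the operators $\theta_1^i\theta_2^jT$ are $H$, $H^\Gamma$, and their transposes, and $\sep$ takes the same value on all four. Fix $k$, and let $p$ be a multiple of $2k$. In \eqref{eq:product} for $R=1+\epsilon T$, group the factors in each row into blocks of length $2k$. A block has the form $1+\epsilon G+O_k(\epsilon^2)$, where $G=\sum_i(\theta_1^i\theta_2^jT)_{A_jB_i}$. Fact \ref{fact:definetti}, applied separately to the even and the odd $i$, gives $\re G\leq2k\sep(H)+2c$. Here $c$ depends only on the dimensions and the bound on $T$. Thus every block has operator norm at most
\[
\beta=1+2\epsilon(k\sep(H)+c)+O_k(\epsilon^2).
\]
It follows that $Z_{p,q}(R)\leq d_A^qd_B^p\beta^{pq/2k}$, and so
\[
\kappa(1+\epsilon T)\leq\beta^{1/2k}=1+\epsilon(\sep(H)+c/k)+O_k(\epsilon^2).
\]
Since $k$ was arbitrary, the lemma follows.
\end{proof}

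\subsection{Functionals defined by extensions}

Conditional mutual information enters through the following construction.

\begin{lem}\label{lem:ring}
Let $\psi\in A\otimes B\otimes G\otimes H$ be a unit vector. There are entire vector-valued functions $\psi_1,\psi_2$, bounded on $\overline\bS$, such that $\psi_1(0)=\psi_2(0)=\psi$ and
\begin{equation}\label{eq:derivative}
\langle\psi_2(t),\psi\rangle\langle\psi,\psi_1(t)\rangle=1-\tfrac t4I(A:B|G)_\psi+O(t^2)\qquad(t\downarrow0),
\end{equation}
and such that $X(z)=\tr_{GH}\ket{\psi_1(z)}\bra{\psi_2(\bar z)}$ satisfies $\norm{X}_1\leq1$ on $\partial_0$ and $\kappa^*(X)\leq1$ on $\partial_1$.
\end{lem}

\begin{proof}
We may assume that the marginals $\rho_G$ and $\rho_H$ of $\psi$ are invertible. Take Schmidt decompositions, with nonzero coefficients, across $AG:BH$ and across $BG:AH$:
\[
\psi=\sum_x\lambda_x^{1/2}u_x\otimes u_x'=\sum_y\mu_y^{1/2}w_y\otimes w_y'.
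\]
Define
\[
\psi_1(z)=\rho_G^{-z/4}\rho_H^{-z/4}\sum_x\lambda_x^{1/2+z/4}u_x\otimes u_x',\qquad
\psi_2(z)=\sum_y\mu_y^{1/2+z/4}w_y\otimes w_y'.
\]
These are unit vectors on $\partial_0$, which gives the trace norm bound. The derivative at $0$ of the left side of \eqref{eq:derivative} is $\frac14(S(G)+S(H)-S(AG)-S(BG))$, and $S(H)=S(ABG)$. This proves \eqref{eq:derivative}.

Now let $z\in\partial_1$. We express $\tr(RX(z))=\langle\psi_2(\bar z),R\psi_1(z)\rangle$ as the contraction of nine tiles. Let $\lambda$ and $\mu$ be the diagonal density matrices with entries $\lambda_x$ and $\mu_y$. Define $U_a\ket x=(\bra a\otimes1)u_x\in G$, and let $[u]$ be the three-legged tile given by the matrices
\[
f_a=\rho_G^{-1/4}U_a\lambda^{1/4}.
\]
Define $[u']$, $[w]$, and $[w']$ in the same way, using the pairs $(\rho_H,\lambda)$, $(\rho_G,\mu)$, and $(\rho_H,\mu)$, respectively. Then $\tr(RX(z))$ is the contraction of
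\[
\begin{array}{ccccc}
\rho_H^{1/2-z/4}&\text{---}&[u']&\text{---}&\lambda^{z/4}\\
|&&|&&|\\
\overline{[w']}&\text{---}&R&\text{---}&[u]\\
|&&|&&|\\
\mu^{z/4}&\text{---}&\overline{[w]}&\text{---}&\rho_G^{1/2-z/4}.
\end{array}
\]
Indeed, the total exponents of $\lambda$ and $\mu$ are $1/2+z/4$, and those of $\rho_G$ and $\rho_H$ are $-z/4$. Each corner matrix has Schatten $4$-norm one. By Lemma \ref{lem:tiles}, it remains to show that $\kappa([u])\leq1$, the other three sides being analogous.

The map $\cU(Y)=\sum_aU_aYU_a^*$ is a channel with $\cU(\lambda)=\rho_G$. As in \cite{Beigi}, consider
\[
\cU_\zeta(Y)=\rho_G^{-\zeta/2}\,\cU(\lambda^{\zeta/2}Y\lambda^{\zeta/2})\,\rho_G^{-\zeta/2}.
\]
Up to multiplication by unitaries, this is a channel on $\partial_0$ and a unital completely positive map on $\partial_1$. So it is contractive for $\norm{\cdot}_1$ on $\partial_0$ and for $\norm{\cdot}_\infty$ on $\partial_1$. By Stein interpolation, $\cU_{1/2}$ is contractive for $\norm{\cdot}_2$. Its matrix is $\sum_af_a\otimes\overline{f_a}$, so $\kappa([u])\leq1$ by Lemma \ref{lem:tiles} (3).
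\end{proof}

\section{Lattice entanglement}\label{sec:measure}

For a bipartite system $A\otimes B$, put $\ell=\max(1,2\log d)$. By Lemma \ref{lem:operators} (4), the norms $\kappa^*$ and $\norm{\cdot}_1$ differ by a factor of at most $e^\ell$. Let $\cR$ be the set of admissible functions $R$, with values in the operators on $A\otimes B$, such that
\[
\norm{R(z)}_\infty\leq1\text{ on }\partial_0,\qquad\kappa(R(z))\leq1\text{ on }\partial_1.
\]
For $0<t<1$ define the norm
\[
N_t(X)=\sup_{R\in\cR}|\tr(R(t)X)|.
\]
By Fact \ref{fact:duality}, this is the interpolation norm between $\norm{\cdot}_1$ and $\kappa^*$. If $X$ is any bounded analytic function on $\bS$, then subharmonicity of $\log|\tr(RX)|$ gives
\begin{equation}\label{eq:log}
\log N_t(X(t))\leq\int_{\partial_0}\log\norm{X}_1\,d\omega_t+\int_{\partial_1}\log\kappa^*(X)\,d\omega_t.
\end{equation}
In particular $N_t(X)\leq\norm{X}_1^{1-t}\kappa^*(X)^t\leq e^{t\ell}\norm{X}_1$. Since $1\in\cR$, every state $\rho$ has $N_t(\rho)\geq1$.

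The set $\cR$ is invariant under vertical translations. So the three lines theorem on $\{0\leq\re z\leq t\}$ gives $N_s(\rho)\leq N_t(\rho)^{s/t}$ for $s\leq t$. We may therefore define
\begin{equation}\label{eq:def}
E_t(\rho)=\frac2t\log N_t(\rho),\qquad\EL(\rho)=\lim_{t\downarrow0}E_t(\rho)=\inf_tE_t(\rho).
\end{equation}
This function is symmetric in the parties, and it satisfies
\begin{equation}\label{eq:basic}
N_t(\rho)=1+\tfrac t2\EL(\rho)+o(t),\qquad0\leq\EL(\rho)\leq2\log\kappa^*(\rho)\leq2\ell.
\end{equation}

\subsection{Outline of the proof}

We establish the properties of $\EL$ in the following order.
\begin{enumerate}[(1)]
\item Convexity, monotonicity, additivity, and faithfulness are read off from \S\ref{sec:norm}.
\item We show that $N_t$ changes little when a purification of $\rho$ is perturbed. This gives continuity and a rate of convergence in \eqref{eq:def}.
\item The same estimate shows that a purification is almost an eigenvector of every optimal $R(t)$. Optimal operators can then be multiplied with negligible loss, which gives monogamy. Together with Lemma \ref{lem:ring}, it also gives $\EL\leq\Esq$.
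\end{enumerate}

\subsection{Monotonicity, additivity, and faithfulness}

\begin{lem}\label{lem:formal}
$\EL$ is convex and additive, it does not increase on average under LOCC, and $E_D\leq\EL$.
\end{lem}

\begin{proof}
Convexity follows from \eqref{eq:basic} because $N_t$ is a norm. Tensor products of elements of $\cR$ lie in $\cR$, so $N_t(\rho\otimes\sigma)\geq N_t(\rho)N_t(\sigma)$. For the reverse inequality, take tensor products of the functions in Fact \ref{fact:duality} and use Lemma \ref{lem:operators} (6).

Consider a local measurement with Kraus operators $k_x:A\to A'$, and let $V=\sum_x\ket x\otimes k_x$ be the associated isometry. If each $R_x$ belongs to $\cR$ for $A'\otimes B$, then
\[
\sum_xk_x^*R_xk_x=V^*\Bigl(\sum_x\ket x\bra x\otimes R_x\Bigr)V
\]
belongs to $\cR$, by Lemma \ref{lem:operators} (2) and (3). Hence $\sum_xN_t(k_x\rho k_x^*)\leq N_t(\rho)$. The same holds for the other party. By induction on the number of rounds and the triangle inequality, an LOCC protocol that produces $\sigma_j$ with probability $p_j$ satisfies $\sum_jp_jN_t(\sigma_j)\leq N_t(\rho)$. Now \eqref{eq:basic} gives $\sum_jp_j\EL(\sigma_j)\leq\EL(\rho)$.

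Since $\norm{\Phi_M^\Gamma}_\infty=1/M$, Lemma \ref{lem:operators} (5) shows that $z\mapsto M^{z/2}\Phi_M$ belongs to $\cR$. So if LOCC transforms $\rho^{\otimes n}$ into $\sigma$, then
\[
M^{t/2}\tr(\Phi_M\sigma)\leq N_t(\sigma)\leq N_t(\rho)^n.
\]
Thus $E_D(\rho)\leq E_t(\rho)$ for every $t$.
\end{proof}

\begin{lem}\label{lem:faithful}
$\EL(\rho)=0$ if and only if $\rho$ is separable.
\end{lem}

\begin{proof}
Surrounding a tile by four unit vectors shows that $\kappa^*\leq1$ on pure product states. Hence $\EL$ vanishes on separable states, by \eqref{eq:basic}.

Suppose that $\rho$ is entangled. Choose $0\leq P\leq1$ such that $\tr(P\rho)<m$, where $m=-\sep(-P)$ is the minimum of $\tr(P\sigma)$ over separable states. For a small enough $L>0$, there is a number $c$ with
\[
L\tr(P\rho)<c<(1-e^{-L})m.
\]
For $0<\epsilon<1$, let
\[
R(z)=e^{c\epsilon z}\bigl(1-\epsilon(1-e^{-Lz})P\bigr).
\]
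On $\partial_0$, this is a normal operator whose eigenvalues are convex combinations of unimodular numbers, so $\norm{R}_\infty\leq1$. On $\partial_1$ we have $\re(1-e^{-Lz})\geq1-e^{-L}$, and Lemma \ref{lem:tangent} gives
\[
\kappa(R(z))\leq e^{c\epsilon}\bigl(1-\epsilon(1-e^{-L})m+o(\epsilon)\bigr)
\]
uniformly in $z$. Fix $\epsilon$ small enough that $R\in\cR$. Then
\[
N_t(\rho)\geq\tr(R(t)\rho)=1+\epsilon t\bigl(c-L\tr(P\rho)\bigr)+O(t^2),
\]
so $\EL(\rho)>0$.
\end{proof}

\subsection{Perturbing a purification}

An additive correction to an analytic function generally changes its trace norm on $\partial_0$ to first order. Such a loss is too large, because we divide by $t$ in \eqref{eq:def}. We will instead correct the two Hilbert--Schmidt factors from Fact \ref{fact:factor}. The cost is then governed by variances under $\omega_t$, and these are $O(t\ell)$.

\begin{prop}\label{prop:perturb}
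Let $\psi\in A\otimes B\otimes K$ be a purification of $\rho$, and let $u,v\in A\otimes B\otimes K$ be unit vectors. If $0<t\leq1/(100\ell)$, then
\[
\log N_t\bigl(\tr_K\ket u\bra v\bigr)\leq\frac t2\EL(\rho)+Ct\ell r,\qquad\text{where }r=\norm{u-\psi}+\norm{v-\psi}+\sqrt{t\ell}.
\]
\end{prop}

\begin{proof}
We may assume that $d_K\geq d_Ad_B$. Identify vectors in $A\otimes B\otimes K$ with operators $K\to A\otimes B$, so that $\tr_K\ket u\bra v=uv^*$ and $\psi\psi^*=\rho$. In this proof, a norm without a subscript is the Hilbert--Schmidt norm.

\textbf{Step 1: Factorization.} Fix $c$ with $\EL(\rho)/2<c\leq2\ell$, and choose $s\in(0,t)$ with $N_s(\rho)<e^{sc}$. By Fact \ref{fact:duality}, there is an admissible $X_0$ with $X_0(s)=\rho$ whose two boundary norms are at most $e^{sc}$. The function $X(z)=e^{-sc-\ell z}X_0(z)$ satisfies
\[
\kappa^*(X)\leq e^{-\ell}\text{ on }\partial_1,\qquad\norm{X}_1\leq1\text{ on }\overline\bS,\qquad X(s)=\lambda\rho,
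\]
where $\lambda=e^{-s(c+\ell)}$. By Fact \ref{fact:factor}, $X=ab$ for analytic functions $a(z):K\to A\otimes B$ and $b(z):A\otimes B\to K$ with $\norm a,\norm b\leq1$.

Let $m_\pm=(a(s)\pm b(s)^*)/2$. Then $m_+m_+^*-m_-m_-^*=\re X(s)$, so $m_+m_+^*\geq\lambda\psi\psi^*$. Consequently,
\[
\norm{\psi^*m_+}_1=\tr\bigl[(\psi^*m_+m_+^*\psi)^{1/2}\bigr]\geq\lambda^{1/2}\tr(\psi^*\psi)\geq\lambda.
\]
After replacing $(a,b)$ by $(aw,w^*b)$ for a suitable unitary $w$ on $K$, we have $\re\tr(\psi^*m_+)\geq\lambda$.

\textbf{Step 2: The factors at $t$.} The two functions
\[
\tr\bigl(a(z)b(z)\bigr)\qquad\text{and}\qquad\tfrac12\tr\bigl(\psi^*a(z)+b(z)\psi\bigr)
\]
are analytic and bounded by $1$. At $s$, their real parts are at least $\lambda\geq1-s(c+\ell)$. By Lemma \ref{lem:harnack}, their real parts at $t$ are at least $1-\eta$, where
\[
\eta=t(c+\ell)(1+3t^2)\leq4t\ell.
\]
It follows that
\begin{equation}\label{eq:att}
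\norm{a(t)}^2+\norm{b(t)}^2\geq2(1-\eta),\qquad
\norm{a(t)-\psi}^2+\norm{b(t)^*-\psi}^2\leq4\eta.
\end{equation}

\textbf{Step 3: The correction.} Put
\[
\delta=\sqrt{1-\eta}\,u-a(t),\qquad\delta'=\sqrt{1-\eta}\,v^*-b(t),\qquad g(z)=e^{-4\ell(z-t)}.
\]
By \eqref{eq:att}, both $\norm\delta$ and $\norm{\delta'}$ are at most $\min(2,Cr)$. Let $\tilde a=a+g\delta$, $\tilde b=b+g\delta'$, and $\tilde X=\tilde a\tilde b$. Then $\tilde X(t)=(1-\eta)uv^*$.

On $\partial_1$ we have $|g|\leq e^{-2\ell}$. Hence $\norm{\tilde X-X}_1\leq Ce^{-2\ell}r$ and $\kappa^*(\tilde X)\leq e^{-\ell}(1+Cr)$ there. Therefore
\begin{equation}\label{eq:right}
\int_{\partial_1}\log\kappa^*(\tilde X)\,d\omega_t\leq-t\ell+Ctr.
\end{equation}

To treat $\partial_0$, set
\[
Q=\norm{\tilde a}^2-\norm a^2+\norm{\tilde b}^2-\norm b^2.
\]
Since $\log x\leq(x^2-1)/2$ and $\norm a,\norm b\leq1$, we have $\log\norm{\tilde X}_1\leq Q/2$. For a bounded analytic function $F$ with values in a Hilbert space, write
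\[
\Var F=\int\norm{F-F(t)}^2\,d\omega_t=\int\norm F^2\,d\omega_t-\norm{F(t)}^2.
\]
By \eqref{eq:att}, $\Var a\leq1-\norm{a(t)}^2\leq2\eta$. Also $\Var g\leq e^{8t\ell}-1\leq Ct\ell$. Since $\Var^{1/2}$ is a seminorm,
\[
\Var\tilde a-\Var a\leq2(\Var a\cdot\Var g)^{1/2}\norm\delta+(\Var g)\norm\delta^2\leq Ct\ell r.
\]
The same bound holds for $b$. The first inequality in \eqref{eq:att} says that $Q(t)\leq0$, so the integral of $Q$ over the whole boundary is at most $Ct\ell r$. On $\partial_1$, which has measure $t$, we have $|Q|\leq Cr$. Hence
\begin{equation}\label{eq:left}
\int_{\partial_0}\log\norm{\tilde X}_1\,d\omega_t\leq\frac12\int_{\partial_0}Q\,d\omega_t\leq Ct\ell r.
\end{equation}

Substituting \eqref{eq:right} and \eqref{eq:left} into \eqref{eq:log} yields
\[
\log N_t(uv^*)\leq-\log(1-\eta)-t\ell+Ct\ell r\leq tc+Ct^2\ell^2+Ct\ell r.
\]
Finally, use $t\ell\leq r$ and let $c\downarrow\EL(\rho)/2$.
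\end{proof}

\begin{cor}\label{cor:continuity}
For all states $\rho,\sigma$ on $A\otimes B$ and $0<t\leq1/(100\ell)$,
\[
0\leq E_t(\rho)-\EL(\rho)\leq C\ell\sqrt{t\ell},\qquad
|\EL(\rho)-\EL(\sigma)|\leq C\norm{\rho-\sigma}_1^{1/2}\log d.
\]
\end{cor}

\begin{proof}
For the first claim, take $u=v=\psi$. For the second, Uhlmann's theorem and the Fuchs--van de Graaf inequality give purifications $\psi$ of $\rho$ and $\varphi$ of $\sigma$ with $\norm{\varphi-\psi}^2\leq\norm{\rho-\sigma}_1$. Take $u=v=\varphi$, divide by $t$, and let $t\downarrow0$; then exchange $\rho$ and $\sigma$. This proves the claim when $d\geq2$, since then $\ell=2\log d$. When $d=1$, all states are separable.
\end{proof}

\subsection{Monogamy and comparison with squashed entanglement}

Let $\cB_t$ be the closure of $\{R(t):R\in\cR\}$. Its elements have operator norm at most $e^{t\ell}$, so it is compact. We call $R_t\in\cB_t$ \emph{optimal for $\rho$} if $\tr(R_t\rho)=N_t(\rho)$. In this subsection, the states are fixed and $t\downarrow0$.

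\begin{lem}\label{lem:eigen}
Let $\psi$ be a purification of $\rho$, and let $R_t$ be optimal for $\rho$. Then the components of $R_t\psi$ and $R_t^*\psi$ orthogonal to $\psi$ have norm $O(t^{3/4})$.
\end{lem}

\begin{proof}
Write $N=N_t(\rho)$. Let $\xi\perp\psi$ be a unit vector, with its phase chosen so that $\langle\psi,R_t\xi\rangle\geq0$. Apply Proposition \ref{prop:perturb} with $u=(\cos\alpha)\psi+(\sin\alpha)\xi$ and $v=\psi$, where $\alpha=t^{3/4}$. Since $e^{t\EL(\rho)/2}\leq N$, we obtain
\[
N\cos\alpha+\langle\psi,R_t\xi\rangle\sin\alpha=\langle\psi,R_tu\rangle\leq N\bigl(1+O(t^{3/2})\bigr).
\]
Hence $\langle\psi,R_t\xi\rangle=O(t^{3/4})$, uniformly in $\xi$. This proves the claim for $R_t^*\psi$. For $R_t\psi$, exchange the roles of $u$ and $v$.
\end{proof}

\begin{lem}\label{lem:monogamy}
$\EL$ is monogamous and strongly superadditive.
\end{lem}

\begin{proof}
Let $\psi$ purify $\rho_{ABB'}$, and let $R_t$ and $R_t'$ be optimal for $\rho_{AB}$ and $\rho_{AB'}$. By Lemma \ref{lem:operators} (2), the pointwise product of functions in $\cR$ for $A:B$ and for $A:B'$ belongs to $\cR$ for $A:BB'$. Hence $R_tR_t'\in\cB_t$. The vector $\psi$ purifies both marginals, so Lemma \ref{lem:eigen} gives
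\[
N_t(\rho_{A:BB'})\geq|\langle R_t^*\psi,R_t'\psi\rangle|\geq N_t(\rho_{AB})N_t(\rho_{AB'})-O(t^{3/2}).
\]
Monogamy follows from \eqref{eq:basic}. To obtain strong superadditivity, apply monogamy to $AA':BB'$, and then discard $A'$ in one term and $A$ in the other.
\end{proof}

\begin{lem}\label{lem:squashed}
$\EL\leq\Esq$.
\end{lem}

\begin{proof}
Let $\psi\in A\otimes B\otimes G\otimes H$ purify an extension $\rho_{ABG}$ of $\rho$, and take $\psi_1,\psi_2,X$ from Lemma \ref{lem:ring}. By \eqref{eq:log}, $N_t(X(t))\leq1$. Let $R_t$ be optimal for $\rho$. The components of $\psi_1(t)$ and $\psi_2(t)$ orthogonal to $\psi$ are $O(t)$. So Lemma \ref{lem:eigen} and \eqref{eq:derivative} give
\[
1\geq|\langle\psi_2(t),R_t\psi_1(t)\rangle|=N_t(\rho)\bigl(1-\tfrac t4I(A:B|G)\bigr)+O(t^{7/4}).
\]
Comparing with \eqref{eq:basic}, we find $\EL(\rho)\leq\frac12I(A:B|G)$.
\end{proof}

\section{Computing lattice entanglement}\label{sec:algorithm}

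\subsection{Reduction to a finite convex program}

The definition of $\EL$ involves a limit in $t$, a limit in the size of the lattice, and a supremum over analytic functions. The first two are controlled by Corollary \ref{cor:continuity} and \eqref{eq:finite}. We now discretize the third. Assume $d\geq2$, so that $e^\ell\leq D=d_Ad_B$. Define $\cR^{(p)}$ and $N_t^{(p)}$ in the same way as $\cR$ and $N_t$, with $\norm{\cdot}_{p,p}$ in place of $\kappa$.

\begin{lem}\label{lem:program}
Given $\rho$ with entries in $\Q(i)$, an even $p$, and rationals $t,\delta\in(0,1/2]$, one can compute $N_t^{(p)}(\rho)$ to within $\delta$ in time polynomial in $D^p$, $1/t$, $1/\delta$, and the length of the input.
\end{lem}

\begin{proof}
In this proof, ``polynomial'' means polynomial in $D/(t\delta)$ unless stated otherwise. Let $R\in\cR^{(p)}$. Since $\cR^{(p)}\subseteq\cR$, we have $\norm{R}_\infty\leq D$ on $\overline\bS$. For a rational $\alpha\in(0,1)$, put $\varphi(z)=(1+\alpha z)^{-2}$ and
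\[
Q(z)=\frac1{1+\alpha^2}\sum_{n\in\Z}(\varphi R)\Bigl(z+\frac{2\pi in}{\alpha^2}\Bigr).
\]
On $\overline\bS$ we have $|\varphi(x+iy)|\leq(1+\alpha^2y^2)^{-1}$. Thus the translate nearest to the real axis has weight $|\varphi|\leq1$, and the other weights sum to at most $\alpha^2$. It follows that $Q\in\cR^{(p)}$ and $\norm{Q(t)-R(t)}_\infty\leq C\alpha D$.

The function $Q$ is periodic in the imaginary direction. Its Fej\'er mean of order $M$ has the form
\begin{equation}\label{eq:trig}
P(z)=\sum_{|k|\leq M}P_ke^{k\alpha^2z}.
\end{equation}
It is an average of vertical translates of $Q$, so it belongs to $\cR^{(p)}$. By Cauchy's estimate, $Q$ is $(D/t)$-Lipschitz on the line $\re z=t$. Hence $\norm{P(t)-Q(t)}_\infty\leq CD/(t\alpha^2\sqrt M)$. We can therefore choose $1/\alpha$ and $M$ of polynomial size so that restricting to functions of the form \eqref{eq:trig} lowers $N_t^{(p)}(\rho)$ by at most $\delta/3$.

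Next, impose the two boundary conditions only on a grid of rational values of $\operatorname{Im}z$ covering one period. By Bernstein's inequality, polynomially many points suffice to ensure that the conditions hold everywhere up to a factor $1+\delta/(3D)$. This raises the optimum by at most $\delta/3$.

We are left with maximizing the linear function $\re\tr(P(t)\rho)$ over a convex set. Use the coordinates $\hat P_k=e^{\max(k,0)\alpha^2}P_k$. The $k$th term of \eqref{eq:trig} is bounded by $\norm{\hat P_k}_\infty$ on $\overline\bS$, so the set contains a ball of inverse polynomial radius about $0$. Each $\hat P_k$ is a Fourier coefficient of $P$ on one of the boundary lines, so the set lies in a ball of polynomial radius. By \eqref{eq:product}, evaluating $\norm{\cdot}_{p,p}$ requires multiplying $p^2$ matrices of size $D^p$. Hence weak membership can be tested to $b$ bits in time polynomial in $b$ and the quantities in the statement. For such convex bodies, weak optimization reduces to weak membership in deterministic polynomial time, by the ellipsoid method \cite[\S4.3]{GLS}. We use it to find the maximum to within $\delta/3$.
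\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmas \ref{lem:formal} and \ref{lem:squashed} give $E_D\leq\EL\leq\Esq$. The two outer quantities equal $S(\rho_A)$ on pure states, so (1) holds. Part (2) is Lemma \ref{lem:faithful}, parts (3) and (4) are in Lemma \ref{lem:formal}, part (5) is Lemma \ref{lem:monogamy}, and part (6) is in Corollary \ref{cor:continuity}.

For (7), use Corollary \ref{cor:continuity} to choose a rational $t$ of order $\epsilon^2/\ell^3$ with $0\leq E_t(\rho)-\EL(\rho)\leq\epsilon/4$. Choose an even $p=O(\epsilon^{-1}\log D)$ with $D^{2/p}\leq e^{\epsilon/8}$. If $R\in\cR$, then $e^{-\epsilon z/8}R(z)$ belongs to $\cR^{(p)}$, by \eqref{eq:finite}. Hence
\[
e^{-t\epsilon/8}N_t(\rho)\leq N_t^{(p)}(\rho)\leq N_t(\rho).
\]
So $(2/t)\log N_t^{(p)}(\rho)$ is within $\epsilon/4$ of $E_t(\rho)$, and $N_t^{(p)}(\rho)\geq1/2$. It remains to apply Lemma \ref{lem:program} with $\delta$ a small constant multiple of $t\epsilon$.
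\end{proof}

\section{Further remarks}\label{sec:further}

\subsection{Private states}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $F$ be the flip on $\C^n\otimes\C^n$. Give each party one qubit and one copy of $\C^n$, and let
\[
\gamma_n=\frac12\bigl(\ket{00}\bra{00}+\ket{11}\bra{11}\bigr)\otimes\frac1{n^2}
+\frac12\bigl(\ket{00}\bra{11}+\ket{11}\bra{00}\bigr)\otimes\frac F{n^2}.
\]
This state is obtained from $\Phi_2\otimes1/n^2$ by applying $F$ controlled on the qubits. It is therefore a private state \cite{HHHO}: measuring the two qubits produces one perfect bit of secret key. Since squashed entanglement bounds the distillable key \cite{Christandl}, we have $\Esq(\gamma_n)\geq\log2$.

For an operator $R$ on $\C^n\otimes\C^n$, the number $\tr(RF)$ is obtained by joining the west leg of $R$ to its north leg, and its east leg to its south leg. On the lattice, each of these two connections uses three corner tiles, all equal to the $n\times n$ identity matrix. Each corner has norm $n^{1/4}$. So Lemma \ref{lem:tiles} gives $|\tr(RF)|\leq n^{3/2}\kappa(R)$, that is, $\kappa^*(F/n^2)\leq n^{-1/2}$.

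The first summand of $\gamma_n$ is a separable state, so its $\kappa^*$-norm is at most $1$. Matrix units also have $\kappa^*$-norm at most $1$. By Lemma \ref{lem:operators} (6), $\kappa^*(\gamma_n)\leq1+n^{-1/2}$. Now \eqref{eq:basic} gives $\EL(\gamma_n)\leq2/\sqrt n$.
\end{proof}

\subsection{The tempered negativity}

Each element of $\cR$ gives a lower bound on $N_t$. As an example, consider the tempered logarithmic negativity of Lami and Regula \cite{LR},
\[
E_\tau(\rho)=\log\sup\bigl\{\tr(W\rho):W=W^*,\ \norm{W^\Gamma}_\infty\leq1,\ \norm{W}_\infty=\tr(W\rho)\bigr\}.
\]
Let $W\neq0$ be feasible and put $w=\norm W_\infty$. By Lemma \ref{lem:operators} (5), the function $w^{z/2-1}W$ belongs to $\cR$, so $N_t(\rho)\geq w^{t/2}$. Therefore $E_\tau\leq\EL$. Since $\Esq$ is at most the entanglement cost \cite{CW}, lattice entanglement is a computable lower bound on the cost that is additive, faithful, and at least as strong as $E_\tau$.

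\subsection{Remaining questions}

Lemma \ref{lem:faithful} is qualitative. For squashed entanglement, \cite{BCY} gives a dimension-free lower bound in terms of the one-way LOCC distance to the separable states, and we do not know whether $\EL$ satisfies such a bound. We also do not know whether a computable measure with properties (1)--(6) can bound the distillable key from above. A proof that $\Esq$ is computable would answer the second question.

\begin{thebibliography}{99}

\bibitem{AS} R.~G. Ahmed and G.~Smith. No cardinality bound for squashed entanglement. Preprint, arXiv:2609.14031, 2026.

\bibitem{AF} R.~Alicki and M.~Fannes. Continuity of quantum conditional information. \emph{J. Phys. A}, 37:L55--L57, 2004.

\bibitem{Baxter} R.~J. Baxter. Variational approximations for square lattice models in statistical mechanics. \emph{J. Stat. Phys.}, 19:461--478, 1978.

\bibitem{Beigi} S.~Beigi. Sandwiched R\'enyi divergence satisfies data processing inequality. \emph{J. Math. Phys.}, 54:122202, 2013.

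\bibitem{BBPS} C.~H. Bennett, H.~J. Bernstein, S.~Popescu, and B.~Schumacher. Concentrating partial entanglement by local operations. \emph{Phys. Rev. A}, 53:2046--2052, 1996.

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om. \emph{Interpolation Spaces: An Introduction}. Springer, 1976.

\bibitem{BCY} F.~G. S.~L. Brand\~ao, M.~Christandl, and J.~Yard. Faithful squashed entanglement. \emph{Commun. Math. Phys.}, 306:805--830, 2011. Corrected version, arXiv:1010.1750.

\bibitem{Christandl} M.~Christandl. \emph{The Structure of Bipartite Quantum States: Insights from Group Theory and Cryptography}. PhD thesis, University of Cambridge, 2006. arXiv:quant-ph/0604183.

\bibitem{CKMR} M.~Christandl, R.~K\"onig, G.~Mitchison, and R.~Renner. One-and-a-half quantum de Finetti theorems. \emph{Commun. Math. Phys.}, 273:473--498, 2007.

\bibitem{CSW} M.~Christandl, N.~Schuch, and A.~Winter. Entanglement of the antisymmetric state. \emph{Commun. Math. Phys.}, 311:397--422, 2012.

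\bibitem{CW} M.~Christandl and A.~Winter. ``Squashed entanglement'': an additive entanglement measure. \emph{J. Math. Phys.}, 45:829--840, 2004.

\bibitem{CL} D.~Conlon and J.~Lee. Finite reflection groups and graph norms. \emph{Adv. Math.}, 315:130--165, 2017.

\bibitem{Conj} \emph{Exact multiplicativity under conjugate pairing: $\mathsf{QMA}(k)$ parallel repetition, channel norms, and entanglement}. Preprint, arXiv:2612.47141.

\bibitem{FFF} K.~Fang, H.~Fawzi, and O.~Fawzi. Efficient approximation of regularized relative entropies and applications. Preprint, arXiv:2502.15659, 2025.

\bibitem{FF} H.~Fawzi and O.~Fawzi. Semidefinite programming lower bounds on the squashed entanglement. Preprint, arXiv:2203.03394, 2022.

\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon. Phase transitions and reflection positivity. I. General theory and long range lattice models. \emph{Commun. Math. Phys.}, 62:1--34, 1978.

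\bibitem{GJK} A.~Gadde, S.~Jain, and H.~Kulkarni. Multi-partite entanglement monotones. Preprint, arXiv:2406.17447, 2024.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HHHO} K.~Horodecki, M.~Horodecki, P.~Horodecki, and J.~Oppenheim. Secure key from bound entanglement. \emph{Phys. Rev. Lett.}, 94:160502, 2005.

\bibitem{KW} M.~Koashi and A.~Winter. Monogamy of quantum entanglement and other correlations. \emph{Phys. Rev. A}, 69:022309, 2004.

\bibitem{LBR} L.~Lami, M.~Berta, and B.~Regula. Asymptotic quantification of entanglement with a single copy. Preprint, arXiv:2408.07067, 2024.

\bibitem{LR} L.~Lami and B.~Regula. No second law of entanglement manipulation after all. \emph{Nature Physics}, 19:184--189, 2023.

\bibitem{PV} M.~B. Plenio and S.~Virmani. An introduction to entanglement measures. \emph{Quantum Inf. Comput.}, 7:1--51, 2007.

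\bibitem{Sarason} D.~Sarason. Generalized interpolation in $H^\infty$. \emph{Trans. Amer. Math. Soc.}, 127:179--203, 1967.

\bibitem{SBT} D.~Sutter, M.~Berta, and M.~Tomamichel. Multivariate trace inequalities. \emph{Commun. Math. Phys.}, 352:37--58, 2017.

\bibitem{VW} G.~Vidal and R.~F. Werner. Computable measure of entanglement. \emph{Phys. Rev. A}, 65:032314, 2002.

\bibitem{Wilde} M.~M. Wilde. Recoverability in quantum information theory. \emph{Proc. R. Soc. A}, 471:20150338, 2015.

\bibitem{WCDHW} L.~H. Wolff, M.~Christandl, B.~Durhuus, C.~Hirche, and A.~Winter. Incompressible quantum information. Preprint, arXiv:2611.28361, 2026.

\end{thebibliography}

\end{document}
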